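\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Uniform large deviations principles for diffusions with discontinuous coefficients and oblique reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that small noise diffusions with discontinuous coefficients satisfy Freidlin and Wentzell's uniform large deviations principle. The drift may jump across any subanalytic set, so that interfaces can cross, touch and form cusps in any codimension, and no condition is placed on the direction of the jumps. The diffusion matrix may jump across analytic hypersurfaces in arbitrary position. The same theorem covers oblique reflection in an orthant for every completely-$\mathcal S$ reflection matrix. It is applied to exit times and to the stationary distribution of a stable reflecting Brownian motion. The rate function conjectured for that distribution by Avram, Dai and Hasenbein is proven to be correct in dimensions at most three. A counterexample shows that the conjecture fails in every higher dimension.
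\end{abstract}

\section{Introduction}
Freidlin and Wentzell's theory \cite{fw,dz} measures how unlikely it is that a diffusion with weak noise follows a prescribed path. Its basic object is the equation
\begin{equation}\label{eq:SDE}
dX^\e_x(t)=b(X^\e_x(t))dt+\sqrt\e\,\sigma(X^\e_x(t))dW(t),\qquad X^\e_x(0)=x\in\R^d.
\end{equation}
When the coefficients are Lipschitz and $a=\sigma\sigma^*$ is invertible, the probability of following $\varphi$ decays like $\exp(-I(\varphi)/\e)$, where
\[
I(\varphi)=\frac12\int_0^T(\dot\varphi-b(\varphi))\cdot a(\varphi)^{-1}(\dot\varphi-b(\varphi))\,dt .
\]
Exit times and invariant measures are analyzed by restarting the process, so this estimate is needed uniformly in $x$. Salins \cite{s} determined how the competing notions of uniformity are related. Refining the variational method of \cite{bdm}, he also gave a criterion for the Freidlin--Wentzell uniform large deviations principle (FWULDP). See \cite{st} for recent work on such principles. The criterion compares the process with the solution map of a deterministic control equation. There are two classical situations in which no such map is available.

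The first is the problem of discontinuous statistics \cite{de}, in which $b$ and $a$ jump across interfaces. This happens for switching controls, dry friction and particles that interact through their ranks. The process can slide along an interface, and the cost of doing so depends on its behavior at distances of order $\e$. Korostelev and Leonov \cite{kl}, Chiang and Sheu \cite{cs}, and Bou\'e, Dupuis and Ellis \cite{bde} treated a single flat interface. For lattice jump processes with polyhedral discontinuities, Dupuis and Ellis \cite{de95} obtained a large deviations principle by subadditivity; see also Ignatiouk-Robert \cite{ir}. To our knowledge there is no general theorem for diffusions whose interfaces meet.

The second is oblique reflection at a corner. Semimartingale reflecting Brownian motion (SRBM) in an orthant, the heavy traffic limit of queueing networks, exists exactly when the reflection matrix is completely-$\mathcal S$ \cite{rw,tw}. For such matrices the Skorokhod problem can have many solutions \cite{be}. Avram, Dai and Hasenbein \cite{adh} conjectured that the stationary distribution nevertheless satisfies a large deviations principle whose rate is found by minimizing the Brownian action over all of these solutions. This is known for certain classes with a continuous Skorokhod map \cite{maj,dr}, and in the quadrant the tails can be computed by complex analysis \cite{frk}. Studies of optimal paths in three dimensions, such as \cite{lh}, are motivated by the conjecture.

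The main question of this paper is whether the FWULDP survives in these situations. Theorem \ref{thm:main} shows that it does. It allows any bounded drift that is piecewise continuous on a subanalytic partition, together with either a discontinuous diffusion matrix or a completely-$\mathcal S$ reflection. In particular, for bounded continuous $h$ the functions $-\e\log\E\exp(-h(X^\e_x(t))/\e)$ converge locally uniformly in $x$. This is the vanishing viscosity limit for a Hamilton--Jacobi equation with discontinuities of arbitrary codimension; see \cite{bbci} for the case of a hyperplane. Theorems \ref{thm:stationary} and \ref{thm:conjecture} give the large deviations of the stationary distribution of every stable SRBM, and show that the conjecture of \cite{adh} is true if and only if $d\le3$. The rate function is the integral of a local cost. We do not obtain a closed formula for this cost on the interfaces.

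The proof first replaces the diffusion by a deterministic control problem with steps of size $\e$. This gives a large deviations principle along subsequences, and the difficulty is to show that the rate does not depend on the subsequence. The subadditivity argument of \cite{de95} does not apply near a cusp, because the geometry seen at scale $\e$ changes with $\e$. We argue instead by induction over a Lipschitz stratification \cite{mos,par}. Any cheap way of moving along a stratum can be cut down to one that lives at a single distance scale from it (Lemma \ref{lem:loops}), and tameness of subanalytic sets transfers such a strategy from one sequence of noise levels to any other. The use of supermultiplicative transition probabilities comes from \cite{de95}. The view of a stratification as approximate translation invariance at all scales comes from Halupczok \cite{hal}.

The paper is organized as follows. Section \ref{S:results} states the results. Section \ref{S:counter} gives the counterexample and Section \ref{S:examples} proves the other applications. Sections \ref{S:chains}--\ref{S:indep} prove the main theorem. Appendix \ref{S:micro} contains the estimates at scale $\e$, and Appendix \ref{S:loops} proves Lemma \ref{lem:loops}.

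\section{Assumptions and main results}\label{S:results}
Let $E=[0,\infty)^m\times\R^{d-m}$ with $0\le m\le d$, and let $R$ be a $d\times m$ matrix with columns $R_i$. We study
\begin{equation}\label{eq:main}
X(t)=x+\int_0^tb(X(s))ds+\sqrt\e\int_0^ta^{1/2}(X(s))dW(s)+RY(t).
\end{equation}
A \emph{solution} is a weak solution in which $X$ is continuous and $E$-valued, and each $Y_i$ is adapted, continuous and nondecreasing, starts at $0$, and increases only when $X_i=0$. Equation \eqref{eq:SDE} is the case $m=0$.

The matrix $R$ is \emph{completely-$\mathcal S$} if for every nonempty $K\subset\{1,\dots,m\}$ the principal submatrix $R_{KK}$ maps some positive vector to a positive vector. The transposes $R_{KK}^*$ then have the same property \cite{rw}. A set is \emph{subanalytic} if it is locally the projection of a relatively compact set described by analytic equations and inequalities. A \emph{subanalytic partition} is a locally finite partition of $\R^d$ into such sets. A \emph{step function} is a function that is constant on each set of some subanalytic partition.

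\begin{assumption}\label{assum}\hfill
\begin{enumerate}[(a)]
\item $b$ is bounded and is a uniform limit of step functions.
\item $a$ is bounded and uniformly elliptic. Its restriction to each set of some subanalytic partition extends continuously to the closure of that set. Near every point, $a$ is continuous outside the zero sets of finitely many $C^1$ functions without critical points.
\item If $m\ge1$, then $a$ is continuous and $R$ is completely-$\mathcal S$.
\end{enumerate}
\end{assumption}

Part (a) holds for every bounded drift that is piecewise continuous in the sense of the second sentence of (b). It also holds for every bounded drift with subanalytic graph, such as $-x/|x|$. Solutions exist by \cite{kry} when $m=0$. When $m\ge1$ they are obtained from SRBM \cite{tw,daiw} by freezing $a$ over short time intervals, passing to the limit, and adding the drift by Girsanov's theorem. Uniqueness is not assumed, and $X^\e_x$ denotes any solution starting at $x$.

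\begin{definition}[FWULDP \cite{fw,s}]\label{def:fw}
Let $I_x$ be rate functions on $C([0,T]:E)$ with level sets $\Phi_x(s)=\{I_x\le s\}$, and let $\|\cdot\|$ be the supremum norm. The FWULDP holds over $A\subset E$ if for all $\delta,s_0>0$,
\begin{gather*}
\liminf_{\e\to0}\inf_{x\in A}\inf_{\varphi\in\Phi_x(s_0)}\big(\e\log\Pro(\|X^\e_x-\varphi\|<\delta)+I_x(\varphi)\big)\ge0,\\
\limsup_{\e\to0}\sup_{x\in A}\sup_{s\in[0,s_0]}\big(\e\log\Pro(\dist(X^\e_x,\Phi_x(s))\ge\delta)+s\big)\le0 .
\end{gather*}
\end{definition}

Given a Borel function $L:E\times\R^d\to[0,\infty]$, the \emph{action} of a path $\varphi:[0,T]\to E$ is
\begin{equation}\label{eq:action}
I(\varphi)=\int_0^TL(\varphi(t),\dot\varphi(t))\,dt
\end{equation}
if $\varphi$ is absolutely continuous, and $+\infty$ otherwise. Put $I_x(\varphi)=I(\varphi)$ if $\varphi(0)=x$, and $I_x(\varphi)=+\infty$ otherwise.

\begin{theorem}\label{thm:main}
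Under Assumption \ref{assum} there are a Borel function $L$ and a constant $C_0$ such that the following hold for every $T>0$ and every choice of solutions.
\begin{enumerate}[(a)]
\item The sets $\{\varphi:|\varphi(0)|+I(\varphi)\le s\}$ are compact, and $I(\varphi)\le C_0T$ if $\varphi$ is $1$-Lipschitz.
\item If $x_\e\to x$, then $X^\e_{x_\e}$ satisfies the large deviations principle in $C([0,T]:E)$ with rate function $I_x$.
\item The FWULDP holds over every bounded subset of $E$. If $a$ and $b$ are constant, it holds over all of $E$.
\end{enumerate}
\end{theorem}
Theorem \ref{thm:main} is proven in Sections \ref{S:chains}--\ref{S:indep}.

\begin{corollary}\label{cor:exit}
Let $D$ be bounded and open in $E$, with $\partial D=\partial\overline D$ in the topology of $E$. Suppose that every path $[0,\infty)\to\overline D$ of zero action converges to a given $x_*\in D$. Then the exit time $\tau^\e$ of $X^\e_{x_*}$ from $D$ satisfies $\e\log\E\tau^\e\to\overline V$, where $\overline V$ is the infimum of the action over all paths from $x_*$ to $\partial D$.
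\end{corollary}

Now let $m=d$ and let $a$ and $b$ be constant. Then $X^\e$ has the law of $\e Z(\cdot/\e)$, where $Z$ is the SRBM with data $(b,a,R)$. Write $|u|_a^2=u\cdot a^{-1}u$ and
\[
J(\varphi)=\inf\Big\{\frac12\int_0^T|u|_a^2\,dt:\ \varphi(t)=\varphi(0)+bt+\int_0^tu\,ds+Ry(t)\Big\},
\]
where $y$ is constrained in the same way as $Y$ in \eqref{eq:main}. Solutions with $u=0$ are called \emph{fluid paths}. The SRBM is \emph{stable} if all fluid paths converge to $0$. A stable SRBM has a unique stationary distribution $\pi$ \cite{duw}. Let $V(x)$ and $V_0(x)$ be the infima of $I$ and of $J$ over paths of any duration from $0$ to $x$, and let $\pi^\e(A)=\pi(A/\e)$. The conjecture of \cite{adh} is that, whenever $\pi$ exists, $\pi^\e$ satisfies the large deviations principle with rate function $V_0$.

\begin{theorem}\label{thm:stationary}
For every stable SRBM, $\pi^\e$ satisfies the large deviations principle with rate function $V$. This function is Lipschitz and positively homogeneous of degree one. Furthermore $V\ge V_0$, and $V(x)\ge c|x|$ for some $c>0$.
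\end{theorem}

\begin{theorem}\label{thm:conjecture}\hfill
\begin{enumerate}[(a)]
\item If $d\le3$, then for every positive recurrent SRBM, $\pi^\e$ satisfies the large deviations principle with rate function $V_0$.
\item For every $d\ge4$ there is a stable SRBM with $V\ne V_0$.
\end{enumerate}
\end{theorem}
Theorem \ref{thm:conjecture}(b) is proven in Section \ref{S:counter}. Corollary \ref{cor:exit}, Theorem \ref{thm:stationary} and Theorem \ref{thm:conjecture}(a) are proven in Section \ref{S:examples}.

\medskip
We often use the \emph{oscillation inequality} \cite{be,daiw}: if $\varphi=\psi+Ry$ solves the Skorokhod problem, then on every time interval the oscillations of $\varphi$ and $y$ are at most a constant times that of $\psi$. Hence $\varphi$ and $y$ are absolutely continuous when $\psi$ is. Also, if $\psi_n\to\psi$ uniformly, then solutions for $\psi_n$ converge along a subsequence to a solution for $\psi$.

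\section{Counterexample}\label{S:counter}
Before proving the main theorem, we show why its rate function cannot be read off from the Skorokhod problem. Let $d=4$, let $a$ be the identity, let $b=-(1,1,1,1)$, and let
\[
R=\begin{pmatrix}1&3&0&0\\0&1&3&-8\\3&0&1&-2\\0&0&0&1\end{pmatrix}.
\]
All principal minors are positive, so $R$ is completely-$\mathcal S$. The upper left block is the example of Bernard and El Kharroubi \cite{be}, whose SRBM is transient \cite{bdh}. While the fourth coordinate is positive, the Skorokhod problem lets the first three coordinates rest at zero for free, but the process has to pay to do so.

\begin{proof}[Proof of Theorem \ref{thm:conjecture}(b)]
\emph{Stability.} The fourth coordinate of a fluid path reaches zero and stays there, and from then on $\dot y_4=1$. The first three coordinates then have drift $(-1,-9,-3)$. At almost every time at which a coordinate vanishes, so does its derivative. On the three open faces of the octant the velocities are therefore $(0,-9,0)$, $(26,0,-3)$ and $(-1,0,0)$. On the first two axes they are $(-1,0,0)$ and $(0,-9,0)$. Motion on the third axis would require $\dot y_1=-26$ and does not occur. Thus $\varphi_1+\varphi_2+9\varphi_3$ decreases at rate at least $1$ whenever it is positive.

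\emph{The conjectured rate.} The path $te_4$, $0\le t\le1$, is produced by $u=2e_4$ and $\dot y=\frac14(1,1,1,0)$. Hence $V_0(e_4)\le2$.

\emph{The true rate.} Let $F(x)=x_1+x_2+x_3-4\min(x_1,x_2,x_3)$, and let $\ell_i=(1,1,1,0)-4e_i$ for $i\le3$. Then $\ell_i\cdot b=1$, $\ell_i\cdot R_i=0$ and $|\ell_i|^2=11$. Tanaka's formula gives $dF(X)\ge\ell_{i(t)}\cdot dX$, where $i(t)$ is an index attaining the minimum. By \cite{rw}, no $dY_j$ charges the times at which two coordinates vanish. For $j\le3$ we therefore have $i(t)=j$ for $dY_j$-almost every $t$.

Let $0<\eta\le1/12$, $p=2+\eta/2$ and $\psi(x)=px_4-\eta F(x)$. As long as $X_4>0$,
\[
d\psi(X)\le-(p+\eta)dt+\sqrt\e\,dM,\qquad d\langle M\rangle=(p^2+11\eta^2)dt\le2(p+\eta)dt,
\]
with $M$ a martingale. So $\exp((\psi(X(t))-\psi(X(0)))/\e)$ is bounded by an exponential martingale until $X_4$ vanishes. By Chebyshev's inequality and the lower bound in Theorem \ref{thm:main}(b), every path with $\varphi_4>0$ has action at least the increment of $\psi$ along it.

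Take a path from $0$ to $e_4$, and let $x$ be its last point with $x_4=0$. Its action is at least
\[
V(x)+\psi(e_4)-\psi(x)\ge c|x|+p-4\eta|x|,
\]
where $c$ is from Theorem \ref{thm:stationary}. Choosing $\eta\le c/4$ gives $V(e_4)\ge p>2$.

For $d>4$, add independent one-dimensional reflecting Brownian motions with negative drift. The result is stable and still has $V_0(e_4)\le2$. Projecting on the first four coordinates shows that $V(e_4)>2$.
\end{proof}

\section{Examples -- Exit times and reflecting Brownian motion}\label{S:examples}
\begin{proof}[Proof of Corollary \ref{cor:exit}]
Fix $\delta>0$. By Theorem \ref{thm:main}(a) and the hypothesis, the action of paths in $\overline D\setminus B(x_*,\delta)$ of some fixed duration is bounded away from zero. So there is $T$ such that all such paths of duration $T$ have action greater than $\overline V$.

From any $x\in\overline D$ there is a path of zero action on $[0,T]$. It leaves $\overline D$ or enters $B(x_*,\delta)$. Hence $\overline D$ can be left from $x$, before a time $T'$ independent of $x$, with action at most $\overline V+C\delta$. By Theorem \ref{thm:main}(b) and compactness, for small $\e$ every solution leaves $D$ before $T'$ with probability at least $e^{-(\overline V+C\delta)/\e}$. Thus $\E\tau^\e\le T'e^{(\overline V+C\delta)/\e}$.

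The paths that stay in $\overline D$ on $[0,T]$ and meet $\partial D$ during $[T,T+1]$ form a closed set on which $I\ge\overline V-C_0\delta$. So $\Pro(t\le\tau^\e\le t+1)\le e^{-(\overline V-C\delta)/\e}$ for all $t\ge T$ and small $\e$. The same bound holds for $\Pro(\tau^\e\le T)$. Summing gives the lower bound when $\overline V>0$. When $\overline V=0$ it suffices to note that $\Pro(\tau^\e\ge t)\to1$ for small $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
Theorem \ref{thm:main}(a) shows that $V$ is Lipschitz. It is homogeneous because $sX^\e_x(\cdot/s)$ has the law of $X^{s\e}_{sx}$. Suppose that $J(\varphi)>s$. By the oscillation inequality there is $r>0$ such that no solution of the Skorokhod problem within $r$ of $\varphi$ is driven by a noise within $r$ of the compact set $\{\int_0^\cdot u:\frac12\int|u|_a^2\le s\}$. Schilder's theorem gives $I(\varphi)\ge s$. Thus $I\ge J$ and $V\ge V_0$.

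We pass to the limit in the invariance of $\pi^\e$, as in \cite{puh}. By \cite{bl}, $\int e^{c|x|}d\pi<\infty$ for some $c>0$. So $\pi^\e$ is exponentially tight, and every sequence $\e\to0$ has a subsequence along which $\pi^\e$ satisfies a large deviations principle \cite[Lemma 4.1.23]{dz}. The rate function $U$ satisfies $U(x)\ge c|x|$ and $U(0)=0$. It remains to show that $U=V$. Invariance, Theorem \ref{thm:main}(b) and Varadhan's lemma give
\[
\inf_x\{U(x)+h(x)\}=\inf_\varphi\{U(\varphi(0))+I(\varphi)+h(\varphi(T))\}
\]
for all $T$ and all bounded continuous $h$. Hence $U(\varphi(T))\le U(\varphi(0))+I(\varphi)$ for every path, and $U\le V$.

Fix $x$. The same identity provides paths $\varphi_n$ of duration $n^2$ that end within $1/n$ of $x$ and satisfy $U(\varphi_n(0))+I(\varphi_n)\le U(x)+1/n$. They are uniformly bounded, because $U\le U(x)+1$ along them. Each has a piece of duration $n$ with action $O(1/n)$. A subsequence of these pieces converges locally uniformly to a path of zero action. This is a fluid path, so it tends to $0$. Therefore $\min_t|\varphi_n(t)|\to0$ along the subsequence. Since $V(x)\le C_0\min_t|\varphi_n(t)|+I(\varphi_n)+C_0/n$, we get $V(x)\le U(x)$.
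\end{proof}

For $K\subset\{1,\dots,d\}$ let $F_K$ be the set of points of the orthant whose vanishing coordinates are exactly those in $K$. For $v$ with $v_K=0$ let
\[
L_K(v)=\inf\{\tfrac12|v-b-Ry|_a^2:\ y\ge0,\ y_i=0\text{ for }i\notin K\}.
\]
Call $K$ \emph{good} if $|K|\le1$, or if $|K|=2$ and $\det R_{KK}>0$.

\begin{lemma}\label{lem:good}
If $K$ is good, $t>0$ and $x,x+tv\in F_K$, then $V(x+tv)\le V(x)+tL_K(v)$.
\end{lemma}
\begin{proof}
Take $y$ with $y_i>0$ on $K$ and $y_i=0$ elsewhere. We claim that $x+sv$, $s\le t$, is the only fluid path from $x$ for the drift $v-Ry$. This is clear for $|K|\le1$. Let $K=\{1,2\}$. Until another coordinate vanishes, the $K$-coordinates of a fluid path are $z(s)=R_{KK}(Y_K(s)-sy_K)$. Choose $\lambda>0$ with $R_{KK}^*\lambda>0$. Then $\lambda\cdot z$ decreases when $z_1,z_2>0$. Almost everywhere on $\{z_1>0,z_2=0\}$ we have $(R_{KK}^{-1})_{11}\dot z_1=-y_1$, and $(R_{KK}^{-1})_{11}=R_{22}/\det R_{KK}>0$. So $\lambda\cdot z$ decreases there too, and likewise on the other axis. Hence $z\equiv0$ and $Y(s)=sy$, which proves the claim.

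After the drift is changed to $v-Ry$, the oscillation inequality shows that $X^\e_x$ converges in probability to this path. By the usual change of measure bound, the path has action at most $\frac t2|v-b-Ry|_a^2$. Take the infimum over $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conjecture}(a)]
For $d\le3$ a positive recurrent SRBM is stable, $R$ is invertible, and $y^*=-R^{-1}b>0$ \cite{eby,bdh}. So we only need to show that $V\le V_0$.

First, $\det R>0$. Indeed, the map $x\mapsto Rx^+-x^-$ is homotopic to the identity through the maps defined by the matrices $(1-s)R+s\,\mathrm{Id}$. These maps vanish only at $0$, because $R^*$ is completely-$\mathcal S$. The degree is therefore $1$. If $x$ is a preimage of $-b$, then $t\mapsto tx^-$ is a fluid path, so $x^-=0$ and $x=y^*$. Hence the degree is also the sign of $\det R$.

Let $J(\varphi)<\infty$. For almost every $t$ with $\varphi(t)\in F_K$ we have $\dot\varphi_K=0$ and $L_K(\dot\varphi)\le\frac12|u|_a^2$. It suffices to prove $\frac d{dt}V(\varphi)\le L_K(\dot\varphi)$ at such times. For good $K$ this follows from Lemma \ref{lem:good}, and at the origin it is trivial. The remaining case is $d=3$ and, say, $K=\{1,2\}$ with $\det R_{KK}\le0$. By homogeneity of $V$ we must show that
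\[
V(e_3)\le\mu:=\inf\Big\{\frac1{2t}|e_3-tb-y_1R_1-y_2R_2|_a^2:\ t>0,\ y_1,y_2\ge0\Big\}.
\]
The infimum is attained, because $b,R_1,R_2$ are linearly independent and $e_3$ is not in the cone spanned by $R_1,R_2$. If a minimizer has $y_2=0$, apply Lemma \ref{lem:good} on $F_{\{1\}}$ with $v=e_3/t$ and let $x\to0$. This gives $V(e_3)\le\mu$. The case $y_1=0$ is the same.

Otherwise $y_1,y_2>0$, and $p=a^{-1}(e_3-tb-y_1R_1-y_2R_2)/t$ satisfies
\[
p\cdot R_1=p\cdot R_2=0,\qquad p\cdot b=-\tfrac12p\cdot ap,\qquad p_3=\tfrac t2\,p\cdot ap .
\]
We have $p\ne0$, since otherwise $s\mapsto se_3/t$ is a fluid path. So $p_3>0$ and $p\cdot R_3=-p\cdot b/y_3^*>0$. But $p_3=(p\cdot R_3)(R^{-1})_{33}$ and $(R^{-1})_{33}=\det R_{KK}/\det R\le0$, a contradiction.
\end{proof}

\section{Reduction to a deterministic problem}\label{S:chains}
We begin the proof of Theorem \ref{thm:main}. Given the past, the future of a solution is again a solution. We use this in place of the Markov property. The next two lemmas are proven in Appendix \ref{S:micro}.

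\begin{lemma}\label{lem:basic}\hfill
\begin{enumerate}[(a)]
\item For each $\alpha>0$ there is $\kappa(\alpha)$ such that every solution satisfies
\[
\Pro\Big(\sup_{s\le t}|X(s)-X(0)|\ge r\Big)\le\exp\Big(-\frac{\alpha r-\kappa(\alpha)(t+\e)}\e\Big).
\]
\item For $r,M>0$ there is $c>0$ such that $\Pro(|X(t\e)-z|<r\e)\ge c$ whenever $\frac12\le t\le1$, $z\in E$ and $|z-X(0)|\le M\e$.
\end{enumerate}
\end{lemma}

Fix a continuous $\chi:\R^d\to[0,1]$ that equals $1$ for $|y|\le\frac12$ and $0$ for $|y|\ge1$. For $x,z\in E$ and $k\in\N$, let $\underline q^\e_k(x,z)$ and $\overline q^\e_k(x,z)$ be the infimum and the supremum of $\E\chi((X(k\e)-z)/\e)$ over all solutions with $|X(0)-x|<\e$. After $\kappa$ is enlarged, Lemma \ref{lem:basic}(a) gives
\begin{equation}\label{eq:length}
\alpha|z-x|\le-\e\log\overline q^\e_k(x,z)+\kappa(\alpha)k\e .
\end{equation}

\begin{lemma}\label{lem:harnack}
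There is a constant $C$ with the following property. Let $0<\eta<1$ and $M,A\ge1$. For every large $k$ there is $\e_0>0$ such that
\[
\overline q^\e_k(x,z)\le e^{C\eta k}\,\underline q^\e_{\lceil(1+\eta)k\rceil}(x,z)\qquad\text{if }\e<\e_0,\ |x|\le A,\ |z-x|\le Mk\e .
\]
\end{lemma}

A \emph{step} is a triple $(x,z,k)\in E\times E\times\N$. It has \emph{duration} $k\e$, \emph{cost} $-\e\log\underline q^\e_k(x,z)$ and \emph{size} $\max(k,|z-x|/\e)$. A \emph{chain} is a finite sequence of steps, each starting where the previous one ends. Durations and costs are added, and the size of a chain is the largest size of its steps. We also view a chain as a piecewise linear path.

Any solution that starts within $\e$ of the first vertex of a chain is within $\e$ of all later vertices, at the corresponding times, with probability at least $e^{-\mathrm{cost}/\e}$. By Lemma \ref{lem:basic}(b), a step of size at most $N$ costs at most $C(N)\e$. The \emph{link} from $x$ to $z$ is the chain of $\lceil|z-x|/\e\rceil$ equal steps with $k=1$. Its duration and cost are $O(|z-x|+\e)$.

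\begin{lemma}\label{lem:finite}
For $\eta,A>0$ there are $N$ and $\e_0>0$ with the following property. Let $\e<\e_0$, $x,z\in E$, $t\in\e\N$, $c\ge0$ and $|x|+t+c\le A$. Suppose that some solution with $|X(0)-x|<\e$ satisfies $\Pro(|X(t)-z|<\e)\ge e^{-c/\e}$. Then there is a chain of size at most $N$ from $x$ to $z$ with
\[
|\mathrm{duration}-t|\le\eta(t+c)+N\e,\qquad\mathrm{cost}\le c+\eta(t+c)+N\e .
\]
In particular, this applies when some chain from $x$ to $z$ has duration $t$ and cost $c$.
\end{lemma}
\begin{proof}
It suffices to treat $\eta\le\frac12$ and to prove the bounds with $C\eta$ in place of $\eta$. Let $M=\max(1,\eta\kappa(2/\eta))$ and let $k$ be large. By Lemma \ref{lem:basic}(b), after increasing $t$ and $c$ by $O(k\e)$ we may assume that $t=\nu k\e$ with $\nu\in\N$ and that $\Pro(|X(t)-z|\le\e/2)\ge e^{-c/\e}$.

Let $G$ be a maximal $\e/2$-separated subset of $E$. Then
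\[
e^{-c/\e}\le\sum\prod_{i=1}^\nu\overline q^\e_k(x_{i-1},x_i),
\]
where $x_0=x$, $x_\nu=z$, and the sum is over $x_1,\dots,x_{\nu-1}\in G$. For large $k$ the weights $\prod_i\exp(-\eta k-\eta|x_i-x_{i-1}|/\e)$ have sum at most $1$. So there is one sequence for which $\bar c=-\e\sum\log\overline q^\e_k(x_{i-1},x_i)$ and $\ell=\sum|x_i-x_{i-1}|$ satisfy $\bar c\le c+\eta(t+\ell)$. By \eqref{eq:length}, $\ell\le\bar c+\kappa(1)t$. Hence $\ell\le C(t+c)$ and $\bar c\le c+C\eta(t+c)$. In particular, $|x_i|\le CA$.

By \eqref{eq:length} with $\alpha=2/\eta$, the increments longer than $Mk\e$ have total length at most $\eta\bar c$. Their total duration is at most their total length. Replace them by links. Replace each other increment by the step $(x_{i-1},x_i,\lceil(1+\eta)k\rceil)$, and bound its cost by Lemma \ref{lem:harnack}. The resulting chain has the required properties.
\end{proof}

\section{Large deviations along a sequence}\label{S:windows}
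To avoid extracting subsequences, fix a nonprincipal ultrafilter on $\N$. From now on, limits in $n$ are taken along it, and ``almost all $n$'' means a set of $n$ belonging to it. We use the following \emph{diagonal principle}. If, for each $j$, a statement $P_j(n)$ holds for almost all $n$, then there is $j(n)\to\infty$ such that $P_1(n),\dots,P_{j(n)}(n)$ hold for almost all $n$. To see this, take the largest such $j(n)\le n$.

A \emph{window} is a sequence $w=(z_n,\rho_n,\e_n)$ with $z_n\in\R^d$ bounded, $0<\rho_n\le1$, $\e_n>0$ and $\e_n/\rho_n\to0$. For $A\subset\R^d$, let $A^w$ be the closed set of all limits of $(x_n-z_n)/\rho_n$ with $x_n\in A$. To view a chain with noise level $\e_n$ in $w$, we map its vertices by $x\mapsto(x-z_n)/\rho_n$ and divide its duration and cost by $\rho_n$. Its \emph{data} are then its duration and its two endpoints. For $t>0$ define
\begin{gather*}
S^w_t(x,y)=\sup_{r>0}\ \lim_n\ \inf\{\text{cost in $w$ of chains with data within $r$ of }(t,x,y)\},\\
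L^w(x,v)=\liminf_{h\downarrow0,\ v'\to v}\frac1hS^w_h(x,x+hv').
\end{gather*}
By the diagonal principle, $S^w_t(x,y)$ is the least limiting cost of chains whose data converge to $(t,x,y)$. It is lower semicontinuous, so $L^w$ is Borel. Joining chains by links gives $S^w_{s+t}(x,z)\le S^w_s(x,y)+S^w_t(y,z)$. For $x,y\in E^w$ we also have
\begin{equation}\label{eq:Sbounds}
\alpha|y-x|\le S^w_t(x,y)+\kappa(\alpha)t,\qquad S^w_t(x,y)\le C(M)t\ \text{ if }|y-x|\le Mt .
\end{equation}
Let $I^w$ be the action \eqref{eq:action} defined by $L^w$ for paths in $E^w$. The next lemma is a version of the usual metric derivative argument.

\begin{lemma}\label{lem:integral}\hfill
\begin{enumerate}[(a)]
\item $I^w(\varphi)$ is the supremum of $\sum_iS^w_{t_i-t_{i-1}}(\varphi(t_{i-1}),\varphi(t_i))$ over partitions of $[0,T]$.
\item Consider chains whose data in $w$ converge to $(T,x,y)$, whose costs in $w$ are bounded, and whose longest steps have durations tending to $0$ in $w$. They converge uniformly to a path $\varphi$, and $I^w(\varphi)$ is at most their limiting cost.
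\item $S^w_T(x,y)$ is the infimum of $I^w$ over paths of duration $T$ from $x$ to $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $F(t)$ be the supremum for the interval $[0,t]$. If $F(T)<\infty$, then $\varphi$ is absolutely continuous by \eqref{eq:Sbounds}. Since $F(t+h)-F(t)\ge S^w_h(\varphi(t),\varphi(t+h))$, we have $F'\ge L^w(\varphi,\dot\varphi)$ almost everywhere. Thus $F(T)\ge I^w(\varphi)$.

Conversely, let $I^w(\varphi)<\infty$ and $\eta>0$. For almost every $t$ there are arbitrarily small $h$ and points $z\in E^w$ with
\[
|z-\varphi(t+h)|\le\eta h,\qquad S^w_h(\varphi(t),z)\le\int_t^{t+h}L^w(\varphi,\dot\varphi)\,ds+\eta h .
\]
Vitali's theorem gives finitely many disjoint intervals $[t,t+h]$ of this kind whose complement $G$ has $\int_G(1+|\dot\varphi|)\le\eta$. Join the corresponding pieces by segments traversed at unit speed. Their total length is at most $\eta(T+1)$. Hence $S^w_{T'}(\varphi(0),\varphi(T))\le I^w(\varphi)+O(\eta)$ for some $T'=T+O(\eta)$. Lower semicontinuity gives $S^w_T(\varphi(0),\varphi(T))\le I^w(\varphi)$. Apply this on each interval of a partition.

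(b) The chains are asymptotically equicontinuous by \eqref{eq:length}. Cut them at the vertices nearest to the times of a partition and use (a).

(c) Take chains attaining $S^w_T(x,y)$. By Lemma \ref{lem:finite} and the diagonal principle, we may assume that they satisfy the hypothesis of (b). The reverse inequality is part of (a).
\end{proof}

\begin{lemma}\label{lem:tube}
Let $w=(0,1,\e_n)$, let $\varphi\in C([0,T]:E)$ and let $x_n\to\varphi(0)$. Then
\[
\lim_{r\to0}\lim_n\e_n\log\Pro(\|X^{\e_n}_{x_n}-\varphi\|<r)=-I^w(\varphi).
\]
\end{lemma}
\begin{proof}
Fix a partition and round its times down to multiples of $\e_n$. The probability is at most the product, over $i$, of the supremum of the probabilities of moving from $B(\varphi(t_{i-1}),2r)$ to $B(\varphi(t_i),2r)$ in the allotted time. Cover the second ball by $O(\e_n^{-d})$ balls of radius $\e_n$ and apply Lemma \ref{lem:finite}. As $r\to0$, the exponential rate of the $i$th factor is at least $S^w_{t_i-t_{i-1}}(\varphi(t_{i-1}),\varphi(t_i))$. Lemma \ref{lem:integral}(a) gives the upper bound.

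For the lower bound let $I^w(\varphi)<\infty$. Take optimal chains for the intervals of a fine partition and join them by links, starting at $x_n$. With probability at least $\exp(-(I^w(\varphi)+o(1))/\e_n)$, the process is within $o(1)$ of each $\varphi(t_i)$ at a time $t_i+o(1)$. If the mesh is small enough, Lemma \ref{lem:basic}(a) shows that the probability of an oscillation larger than $r/2$ on some interval of twice that length is at most $\exp(-(I^w(\varphi)+1)/\e_n)$.
\end{proof}

\section{Independence of the sequence -- Proof of Theorem \ref{thm:main}}\label{S:indep}
Until the last proof of this section, assume that $b$ is a step function.

\subsection{Stratifications and similar windows}
Fix a closed ball $\mathcal B$. By Parusi\'nski's theorem on Lipschitz stratifications \cite{par}, there are closed subanalytic sets $\emptyset=\Sigma_{-1}\subset\Sigma_0\subset\dots\subset\Sigma_d=\mathcal B$ with properties (G1) and (G2) below. Property (G3) holds for all bounded subanalytic sets of dimension at most $l$ \cite{yc}.
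\begin{enumerate}[(G1)]
\item $\Sigma_l\setminus\Sigma_{l-1}$ is empty or is a smooth $l$-manifold with finitely many components, called strata. The intersections of $\mathcal B$ with $E$, with its faces, and with the sets of the partitions for $a$ and $b$ are unions of strata.
\item For $z\in\Sigma_l\setminus\Sigma_{l-1}$, each unit tangent vector to $\Sigma_l$ at $z$ extends to a vector field on $\mathcal B$ that is tangent to all strata and has Lipschitz constant at most $C(1+1/\dist(z,\Sigma_{l-1}))$. Its flow preserves the strata.
\item The part of $\Sigma_l$ in any ball of radius $\rho$ can be covered by $C\delta^{-l}$ balls of radius $\delta\rho$, for all $0<\delta<1$.
\end{enumerate}
Property (G2) is the extension property of Lipschitz stratifications, applied to the field on $\Sigma_{l-1}\cup\{z\}$ that vanishes on $\Sigma_{l-1}$.

Let $x_n\in E$ converge to an interior point of $\mathcal B$, and let $\e_n\to0$. The \emph{picture} of $(x_n,\e_n)$ consists of $\lim x_n$ and, for each stratum $A$, the set of limits of points of $(A-x_n)/\e_n$.

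\begin{lemma}\label{lem:picture}
For steps $(x_n,z_n,k)$ of bounded size, the limit of $\mathrm{cost}/\e_n$ depends only on $k$, on $\lim(z_n-x_n)/\e_n$, and on the picture of $(x_n,\e_n)$.
\end{lemma}
The proof is given in Appendix \ref{S:micro}.

\medskip
Call a subset of a Euclidean space \emph{definable} if it is obtained from the strata and from polynomial inequalities with rational coefficients by finitely many Boolean operations, products and coordinate projections. There are countably many definable sets. By Gabrielov's theorem, every definable subset of $\R$ is a finite union of points and intervals \cite{vdd}. Two sequences $\xi_n,\xi'_n$ in the same Euclidean space are \emph{similar} if every definable set that contains $\xi_n$ for almost all $n$ also contains $\xi'_n$ for almost all $n$. This is an equivalence relation, and it has the following properties.
\begin{enumerate}[(S1)]
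\item Any two windows $(0,1,\e_n)$ and $(0,1,\e'_n)$ are similar.
\item If $\xi_n$ and $\xi'_n$ are similar, then for every sequence $\zeta_n$ there is $\zeta'_n$ such that $(\xi_n,\zeta_n)$ and $(\xi'_n,\zeta'_n)$ are similar.
\item Rational functions with rational coefficients have the same limits along similar sequences. Similar windows have $A^w=A^{w'}$ for definable $A$, and similar sequences $(x_n,\e_n)$ have the same picture.
\end{enumerate}
Property (S1) is Gabrielov's theorem. For (S2), list the definable sets that contain $(\xi_n,\zeta_n)$ for almost all $n$. The projection of the intersection of the first $j$ of them contains $\xi'_n$ for almost all $n$, and the diagonal principle applies. For (S3), test against balls with rational centers and radii.

A window is \emph{small} if $\rho_n\to0$ and $\lim z_n$ is interior to $\mathcal B$. Its \emph{level} is the least $l$ with $\Sigma_l^w\ne\emptyset$. The main step is the following.

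\begin{theorem}\label{thm:similar}
If $w$ and $w'$ are similar small windows, then $S^w=S^{w'}$.
\end{theorem}

The proof is by downward induction on the level. Away from $\Sigma_l$, the induction hypothesis is used through magnification.

\begin{lemma}\label{lem:zoom}
Suppose that Theorem \ref{thm:similar} holds for all levels greater than $l\ge-1$. Let $w,w'$ be similar windows and let $y\in E^w\setminus\Sigma_l^w$, with $\lim(z_n+\rho_ny)$ interior to $\mathcal B$. Then $L^w(y,\cdot)=L^{w'}(y,\cdot)$.
\end{lemma}
\begin{proof}
Suppose that $L^w(y,v)<A<L^{w'}(y,v)$. Choose $h_j\to0$ and $v_j\to v$ with $S^w_{h_j}(y,y+h_jv_j)<Ah_j$. Choose rational $y_j$ and $g_j$ with $|y_j-y|+|g_j-h_j|=o(h_j)$. The windows
\[
w_j=(z_n+\rho_ny_j,\rho_ng_j,\e_n),\qquad w'_j=(z'_n+\rho'_ny_j,\rho'_ng_j,\e'_n)
\]
are similar. In $w_j$ there are, for almost all $n$, chains with data within $\delta_j$ of $(1,0,v)$ and cost at most $A+\delta_j$, where $\delta_j\to0$.

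On the other hand, there is $r>0$ such that, for large $j$ and almost all $n$, every chain in $w'_j$ with data within $r$ of $(1,0,v)$ costs at least $A+r$. Otherwise, adding a link from $y$ would give, for every small $r$, arbitrarily small $h$ and $v'=v+O(r)$ with $S^{w'}_h(y,y+hv')\le(A+O(r))h$.

Now let $j=j(n)\to\infty$ slowly. By the diagonal principle we can keep both statements about chains, and we can arrange that the resulting sequences $u,u'$ are similar windows. They are small, and their level exceeds $l$ because $y\notin\Sigma^w_l$. But $S^u_1(0,v)\le A<S^{u'}_1(0,v)$, a contradiction.
\end{proof}

\subsection{Motion along a stratum}
Let $w$ be a small window of level $l$ with $z_n\in\Sigma_l$. Let $\T_n$ be the tangent space of $\Sigma_l$ at $z_n$, let $\T=\lim\T_n$, and call $z_n+\T_n^\perp$ the \emph{slice}. Choose $r_n\to0$ with $\rho_n\ll r_n\ll\dist(z_n,\Sigma_{l-1})$. Extend an orthonormal basis $e_1,\dots,e_l$ of $\T_n$ by (G2), and let $\phi^1,\dots,\phi^l$ be the flows. On $B(z_n,r_n)$ define
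\[
\Theta_n\Big(x+\sum_is_ie_i\Big)=\phi^1_{s_1}\circ\dots\circ\phi^l_{s_l}(x)\qquad\text{for $x$ in the slice}.
\]
The fields have Lipschitz constants $o(1/r_n)$, so the Lipschitz constant of $\Theta_n-\mathrm{id}$ tends to $0$. Points that differ by a vector of $\T_n$ are mapped to the same stratum.

Within $B(z_n,r_n/2)$, the set $\Theta_n^{-1}(\Sigma_l)$ is therefore a union of translates of $\T_n$. By (G3) with $\delta\to0$, their number is at most a constant $q$. In particular,
\begin{equation}\label{eq:planes}
\Sigma^w_l\text{ is a finite union of translates of }\T .
\end{equation}
In the same ball, $\Theta_n^{-1}(E)$ coincides with the convex set
\[
D_n=\T_n+\big(E\cap(z_n+\T_n^\perp)\cap B(z_n,r_n/2)\big).
\]

To define the \emph{straightened cost} of a step in $D_n$, translate it along $\T_n$ until it starts in the slice, and take the cost of its image under $\Theta_n$. This cost is invariant under $\T_n$. The picture at $\Theta_n(x_n)$ does not change when $x_n$ is moved along $\T_n$. Apply Lemma \ref{lem:picture} to every sequence of steps of a given bounded size in $D_n\cap B(z_n,r_n/2)$. It shows that the straightened cost of such a step differs from the cost of its image by $o(\e_n)$, uniformly. Thus \emph{applying $\Theta_n$ or $\Theta_n^{-1}$ to chains of bounded size changes costs and displacements by $o(1)$ times the duration}. Together with Lemma \ref{lem:finite}, this shows that $S^w$ is invariant under translations by $\T$.

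Call a chain in $D_n$ a \emph{loop} if its displacement lies in $\T_n$. The next lemma is stated with $\e=1$ and without the index $n$.

\begin{lemma}\label{lem:loops}
Let $D$ be convex and invariant under a subspace $\T$. Let $\Sigma$ be a nonempty union of at most $q$ translates of $\T$, and let $r(x)=\max(1,\dist(x,\Sigma))$. Give each step of size at most $N$ in $D$ a $\T$-invariant weight in $[-A,A]$. For $\eta,\theta>0$ there is $M=M(q,N,A,\eta,\theta)$ with the following property.

Suppose that a loop of size at most $N$ has duration $t$ and weight at most $-2\eta t$. Then there is a loop of size at most $N$, duration $t'\le2t$ and weight less than $-\eta t'$ that spends time at most $\theta t'$ in $\{r<t'/M\}$. Modulo $\T$, it lies in the convex hull of the first loop.
\end{lemma}
The proof is given in Appendix \ref{S:loops}.

\begin{proof}[Proof of Theorem \ref{thm:similar}]
Let $w,w'$ have level $l$, and assume the theorem for all greater levels. This assumption is empty when $l=d$. By Lemma \ref{lem:integral}(c) it suffices to show that $I^w=I^{w'}$. By Lemma \ref{lem:zoom}, $L^w=L^{w'}$ outside $\Sigma^w_l=\Sigma^{w'}_l$.

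By (S2) and (S3), we can recenter both windows at any given point of $\Sigma_l^w$ so that they remain similar and $z_n,z'_n\in\Sigma_l$. By \eqref{eq:planes}, they have the same subspace $\T$. An absolutely continuous path has velocity in $\T$ at almost every time that it spends in $\Sigma^w_l$. By symmetry, it is therefore enough to prove
\begin{equation}\label{eq:goal}
L^w(0,v)\ge L^{w'}(0,v)\qquad\text{for }v\in\T,
\end{equation}
when $z_n,z'_n\in\Sigma_l$ and $0\in E^w$.

The function $L^{w'}(0,\cdot)$ is finite on $\T$ by \eqref{eq:Sbounds}. It is convex there, by translation invariance and Lemma \ref{lem:integral}(c) applied to broken lines in $\T$. Choose $p\in\T$ and $\lambda\in\R$ such that
\begin{equation}\label{eq:support}
L^{w'}(0,v')\ge p\cdot v'-\lambda\quad\text{for }v'\in\T,\qquad\text{with equality at }v'=v .
\end{equation}
The \emph{weight} of a chain with cost $c$, displacement $\Delta$ and duration $t$ is $c-p\cdot\Delta+\lambda t$. Call a sequence of chains \emph{profitable for $w$} if
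\begin{itemize}
\item the chains have bounded size, start within $o(\rho_n)$ of $z_n$, and have durations $t_n=o(\rho_n)$;
\item $\lim\Delta_n/t_n\in\T$ and $\lim\mathrm{weight}/t_n<0$.
\end{itemize}
After applying $\Theta_n^{-1}$, such chains can be closed into loops without changing these two limits. Indeed, the displacement orthogonal to $\T_n$ is $o(t_n)$. If $t_n/\e_n\to\infty$ we add a link. Otherwise we move the last vertex by $o(\e_n)$ and use Lemma \ref{lem:picture}. The following three claims prove \eqref{eq:goal}.

\medskip
\emph{Claim 1. No sequence is profitable for $w'$.} Close such a sequence into loops, repeat the $n$th loop $\lfloor h\rho'_n/t_n\rfloor$ times, and map back by $\Theta'_n$. With $v'=\lim\Delta_n/t_n$, this gives $S^{w'}_h(0,hv')\le h(p\cdot v'-\lambda-\eta)$ for some $\eta>0$ and all $h>0$. This contradicts \eqref{eq:support}.

\medskip
\emph{Claim 2. If \eqref{eq:goal} fails, some sequence is profitable for $w$.} The definition of $L^w(0,v)$ and the diagonal principle give chains with $\e_n\ll t_n\ll\rho_n$ that have all the required properties except bounded size. Apply Lemma \ref{lem:finite} with a small $\eta$.

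\medskip
\emph{Claim 3. If some sequence is profitable for $w$, then some sequence is profitable for $w'$.} Close the given chains into loops, of size at most $N$ and weight at most $-2\eta$ times their duration, for some $N$ and $\eta>0$. Apply Lemma \ref{lem:loops} in units of $\e_n$, with $\theta=\eta/(2C(N))$ and $C(N)$ from \eqref{eq:Sbounds}. Start the new loops in the slice and map them by $\Theta_n$. We obtain profitable chains $\gamma_n$, with starting points $x_n$ and durations $t_n$, such that $\lim\mathrm{weight}/t_n\le-\eta$.

Suppose first that $\lim t_n/\e_n<\infty$. Then the number of steps, and the integer $k$ of each step, are the same for almost all $n$. Apply (S2) to the list of vertices. By (S3) and Lemma \ref{lem:picture}, the new vertices form a sequence that is profitable for $w'$.

Suppose next that $t_n/\e_n\to\infty$. Then $u=(x_n,t_n,\e_n)$ is a small window. In it the $\gamma_n$ converge to an $N$-Lipschitz path $\varphi$ on $[0,1]$ with
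\[
\varphi(0)=0,\qquad\varphi(1)\in\T,\qquad I^u(\varphi)\le p\cdot\varphi(1)-\lambda-\eta .
\]
By Lemma \ref{lem:loops}, $\gamma_n$ spends time at most $\theta t_n$ within distance $t_n/(2M)$ of $\Sigma_l$. So $\varphi$ spends time at most $\theta$ in $\Sigma^u_l$. By (S2) there is $u'=(x'_n,t'_n,\e'_n)$ such that $(w,u)$ and $(w',u')$ are similar. Lemma \ref{lem:zoom} gives $L^{u'}=L^u$ outside $\Sigma^u_l$, and \eqref{eq:Sbounds} gives $L^{u'}(\varphi,\dot\varphi)\le C(N)$ almost everywhere. Hence
\[
S^{u'}_1(0,\varphi(1))\le I^u(\varphi)+C(N)\theta\le p\cdot\varphi(1)-\lambda-\eta/2 .
\]
By (S3), $|x'_n-z'_n|+t'_n=o(\rho'_n)$. Take chains attaining the left side, and give them bounded size by Lemma \ref{lem:finite}. They are profitable for $w'$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $w=(0,1,\e_n)$ and $w'=(0,1,\e'_n)$. If $b$ is a step function, then (S1), Theorem \ref{thm:similar} and Lemma \ref{lem:zoom} with $l=-1$ give $L^w=L^{w'}$ in the interior of $\mathcal B$. Since $\mathcal B$ is arbitrary, $I^w=I^{w'}$.

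For general $b$, let $\tilde b$ be a step function with $|b-\tilde b|\le\delta$, and let $\tilde I$ be its action. By Girsanov's theorem and H\"older's inequality, for $0<\theta<1$ and each solution for one drift there is a solution for the other such that their laws on $[0,T]$ satisfy $P(A)\le P'(A)^{1-\theta}\exp(C_\theta T\delta^2/\e)$. Lemma \ref{lem:tube} gives
\[
I^w\ge(1-\theta)\tilde I-C_\theta T\delta^2\ge(1-\theta)^2I^{w'}-2C_\theta T\delta^2 .
\]
Let $\delta\to0$ and then $\theta\to0$. By symmetry, $I^w=I^{w'}$ again. Fix one such $w$ and put $L=L^w$.

Part (a) follows from Lemma \ref{lem:integral}(a), the lower semicontinuity of $S^w$, and \eqref{eq:Sbounds}.

Let $x_\e\to x$. Lemma \ref{lem:tube} has the same right side for every sequence $\e_n$. So the ordinary lower and upper limits of $\e\log\Pro(\|X^\e_{x_\e}-\varphi\|<r)$ both tend to $-I_x(\varphi)$ as $r\to0$. This gives the weak large deviations principle \cite[Theorem 4.1.11]{dz}. Lemma \ref{lem:basic}(a) gives exponential tightness along every sequence, and (b) follows.

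By Varadhan's lemma, for bounded continuous $h$,
\[
-\e\log\E\exp(-h(X^\e_{x_\e})/\e)\to\inf_\varphi\{h(\varphi)+I_x(\varphi)\}\qquad\text{whenever }x_\e\to x .
\]
The convergence is therefore uniform on bounded sets $A$, which is the uniform Laplace principle. By \cite[Theorem 2.5]{s}, it is equivalent to the FWULDP when the sets $\bigcup_{x\in A}\Phi_x(s)$ are precompact. They are precompact by (a).

Finally, let $a$ and $b$ be constant and fix $\delta,s_0$. By \eqref{eq:Sbounds} there is $M$ such that paths of action at most $s_0$ stay within $M-\delta$ of their starting points. Put $\hat x_i=\min(x_i,M+1)$ for $i\le m$ and $\hat x_i=0$ for $i>m$. By uniqueness \cite{tw,daiw}, $X^\e_x-x$ and $X^\e_{\hat x}-\hat x$ have the same law until they leave $B(0,M)$. Hence their level sets up to $s_0$ agree after translation, and so do the probabilities in Definition \ref{def:fw}. The points $\hat x$ form a bounded set, and (c) follows.
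\end{proof}

\appendix
\section{Estimates at scale $\e$}\label{S:micro}
The process $Z(t)=(X(\e t)-x)/\e$ solves an equation of the form \eqref{eq:main} in a translate of $E$, with $\e=1$ and the same bounds on the coefficients.

\begin{proof}[Proof of Lemma \ref{lem:basic}]
By the oscillation inequality, $\sup_{t\le1}|Z(t)-Z(0)|$ and the regulator at time $1$ have uniform Gaussian tails. Iterating the resulting exponential moment bound gives (a).

Let $H$ be a hyperplane. Apply It\^o's formula to $g$ of the signed distance from $Z$ to $H$, where $g$ is convex, $|g'|\le2$, and $g''\ge1/\rho$ on $[-\rho,\rho]$. This gives
\begin{equation}\label{eq:occupation}
\int_0^1\Pro(\dist(Z(t),H)\le\rho)\,dt\le C\rho .
\end{equation}
So for a fixed small $\rho$, with probability at least $\frac12$, the process reaches before time $\frac14$ a point that is within $1/\rho$ of $Z(0)$ and at distance at least $\rho$ from $\partial E$. An It\^o process with bounded, uniformly elliptic coefficients follows a given Lipschitz path to a given accuracy with probability bounded below \cite[Section I.8]{bass}. Apply this to a segment that ends near the target and keeps a fixed distance from $\partial E$. No reflection occurs along it, and (b) follows.
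\end{proof}

\begin{lemma}\label{lem:limit}
Let $x_n\in E$ be bounded and let $\e_n\to0$. There is an equation of the form \eqref{eq:main} with $\e=1$, on the limit $E^\infty$ of $(E-x_n)/\e_n$, with the following properties.
\begin{enumerate}[(a)]
\item Its solutions are unique in law. Its coefficients obey the original bounds. Its diffusion matrix is locally constant outside finitely many hyperplanes, whose number is bounded in terms of $\sup|x_n|$.
\item If $X_n$ are solutions with noise levels $\e_n$ and $(X_n(0)-x_n)/\e_n\to y$, then $(X_n(\e_n\cdot)-x_n)/\e_n$ converges in law to its solution starting at $y$.
\item If $b$ is a step function, it is determined by the picture of $(x_n,\e_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $b$ is a step function, and stratify a ball whose interior contains $x=\lim x_n$. By (G3), the limit of $(\Sigma_{d-1}-x_n)/\e_n$ is a closed null set. Every point outside it has a neighborhood that, for almost all $n$, lies in the rescaled copy of one open stratum. There the rescaled coefficients converge uniformly to their limits at $x$ from that stratum. This defines the equation and proves (c). For general $b$, uniform approximation shows that the rescaled drifts converge in $L^d_{\mathrm{loc}}$.

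Each zero set in Assumption \ref{assum}(b) rescales to a hyperplane or disappears. On a compact connected set that avoids these hyperplanes, the rescaled $a$ is continuous and has values within $o(1)$ of a fixed finite set. So its limit is constant there. For $m=0$, uniqueness is the theorem of Bass and Pardoux \cite{bp} on diffusion matrices that are constant on each of finitely many polyhedra. For $m\ge1$, the diffusion matrix is constant, and uniqueness follows from \cite{tw,daiw} and Girsanov's theorem. This proves (a).

The rescaled processes are tight together with their regulators. Krylov's estimate \cite{kry} bounds the expected time integral of a function of the process by its $L^d$ norm. Applied between visits to the boundary, and combined with \eqref{eq:occupation}, it lets us pass to the limit in the drift and in the quadratic variation. The limit thus solves the limiting equation, which proves (b).
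\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:picture}]
Let $\zeta=\lim(z_n-x_n)/\e_n$, and let $Z$ solve the limiting equation. By Lemma \ref{lem:limit}(b), $\underline q^{\e_n}_k(x_n,z_n)$ converges to the infimum of $\E_y\chi(Z(k)-\zeta)$ over $y\in E^\infty$ with $|y|\le1$. This is positive, and Lemma \ref{lem:limit}(c) applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:harnack}]
Let $Z$ be any limiting process from Lemma \ref{lem:limit} with $|x_n|\le A$. It is Markov and satisfies Lemma \ref{lem:basic}. Put $u_j(y)=\E_y\chi(Z(j)-z)$ and $k'=\lceil(1+\eta)k\rceil$. By Lemma \ref{lem:limit}(b), it suffices to prove for large $k$, uniformly over these processes, that
\begin{equation}\label{eq:harnack}
u_k(y)\le e^{C\eta k}u_{k'}(y')\qquad\text{if }|y-y'|\le2,\ |y-z|\le Mk+1 .
\end{equation}

\emph{Step 1. For each $\delta>0$ there is $\delta'>0$ such that, for $|y-y'|\le1$, $\Pro_{y'}(Z(1)\in B)\le\delta'$ implies $\Pro_y(Z(1)\in B)\le\delta$.}

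By Girsanov's theorem we may assume that the drift is zero. Let $H$ be the union of the exceptional hyperplanes and those bounding $E^\infty$. By \eqref{eq:occupation} there is $s\in[\frac12,\frac34]$ with $\Pro_y(\dist(Z(s),H)\le2\rho)\le C\rho$. Outside an event of probability $C\rho$ we also have $|Z(s)-y|\le1/\rho$, and $Z$ moves by less than $\rho$ during $[s,s+\rho^3]$. Away from $H$ the process is a Brownian motion with constant covariance. Apart from mass $C\rho$, the law of $Z(s+\rho^3)$ under $\Pro_y$ is therefore at most $C_\rho$ times Lebesgue measure on
\[
G=\{x\in E^\infty:\ |x-y|\le2/\rho,\ \dist(x,H)\ge\rho\}.
\]
For $x\in G$, Lemma \ref{lem:basic}(b) gives $\Pro_{y'}(|Z(s)-x|<\rho/4)\ge c_\rho$. Using the density of Brownian motion killed outside $B(x,\rho)$, we see that the law of $Z(s+\rho^3)$ under $\Pro_{y'}$ is at least $c'_\rho$ times Lebesgue measure on $G$. The Markov property completes the step.

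\emph{Step 2.} Let $\underline u_j(y)=\inf_{|y'-y|<1}u_j(y')$. Apply Markov's inequality from a point $y'$ with $u_j(y')\le2\underline u_j(y)$, and then Step 1. This gives
\[
\Pro_y\big(u_{j-1}(Z(1))>2\underline u_j(y)/\delta'\big)\le\delta .
\]
Let $\nu=\lceil\theta k\rceil$ with $\theta\le\eta/2$. Stop the martingale $u_{k-j}(Z(j))$ at time $j+1$ for the first $j$ with $u_{k-j-1}(Z(j+1))\le2\underline u_{k-j}(Z(j))/\delta'$, or at time $\nu$ if that comes first. Since $0\le u_j\le1$,
\[
u_k(y)\le\frac2{\delta'}\sup_{j<\nu,\ |x-y|\le\eta k}\underline u_{k-j}(x)+\delta^\nu+\Pro_y\Big(\max_{j\le\nu}|Z(j)-y|>\eta k\Big).
\]
By Lemma \ref{lem:basic}(b), the process can move from $y'$ to $B(x,1)$ in time $k'-k+j$ with probability at least $e^{-C\eta k}$. So the supremum is at most $e^{C\eta k}u_{k'}(y')$. In the same way, $u_{k'}(y')\ge e^{-M'k}$ for some $M'=M'(M)$.

By Lemma \ref{lem:basic}(a), we can choose $\theta$ so small that the last term is at most $e^{-M'k}$ for large $k$. With $\delta=e^{-M'/\theta}$ the middle term has the same bound. As $\delta'$ does not depend on $k$, \eqref{eq:harnack} follows.
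\end{proof}

\section{Proof of Lemma \ref{lem:loops}}\label{S:loops}
We work modulo $\T$, so that loops are closed and $\Sigma$ has at most $q$ points. Links are taken orthogonal to $\T$. Let $\Lambda\ge4qN$ be large, and put $r_j=\Lambda^{j+U}$ for $j\ge0$, with $U$ uniformly distributed on $(0,1]$. A step from $x$ to $z$ \emph{crosses} $r_j$ if exactly one of $r(x),r(z)$ is less than $r_j$. The expected sum of the radii crossed by this step is $|r(x)-r(z)|/\log\Lambda\le N/\log\Lambda$. Fix $U$ such that the sum over all steps of the given loop is at most $Nt/\log\Lambda$.

A \emph{$j$-stay} is a maximal cyclic run of vertices with $r<r_j$, other than the whole loop. Any two stays are nested or disjoint. Each $j$-stay is preceded by a step that crosses $r_j$. Any run of vertices with $r<r_j$ has diameter at most $3qNr_j$, so two of its vertices are joined by a link of at most $4qNr_j$ steps.

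Cut out every stay, innermost first. Close it by a link from its last vertex to its first, and bridge the gap it leaves by the reverse link. This produces a family of loops and adds at most $8qN^2t/\log\Lambda$ steps. Give index $j$ to a loop that comes from a $j$-stay. Give the remaining loop the least index $j$ such that $r<r_j$ at all original vertices. A loop of index $j$ has diameter at most $3qNr_j$, and each of its original steps has an endpoint with $r\ge r_j/\Lambda$. Since $r$ is $1$-Lipschitz and $r\ge1$, we have $r\ge r_j/(\Lambda(N+1))$ along the whole of such a step.

Next, if a loop of index $j$ has duration greater than $3\Lambda r_j$, divide it into pieces with durations in $[\Lambda r_j,3\Lambda r_j]$ and close each piece by a link. This multiplies the total duration by at most $1+4qN/\Lambda$. Every final loop has duration $t'\le4\Lambda r_j$. Its original steps therefore lie in $\{r\ge t'/M\}$, where $M=4\Lambda^2(N+1)$.

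Each original step belongs to exactly one final loop. The total number of added steps is at most $\delta t$, where $\delta\to0$ as $\Lambda\to\infty$. Summing over the final loops,
\[
\sum\Big(\mathrm{weight}+\eta t'+\frac A\theta\,\#\{\text{added steps}\}\Big)\le-\eta t+\delta t\Big(A+\eta+\frac A\theta\Big).
\]
Choose $\Lambda$ so that $\delta\le1$ and the right side is negative. Then some summand is negative. The corresponding loop has $t'\le2t$ and weight less than $-\eta t'$. Because its weight is at least $-At'$, it has fewer than $\theta t'$ added steps, each of duration one. All added vertices lie on segments between earlier vertices, which gives the statement about the convex hull. \qed

\end{document}
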